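# A Stein Effect for Confidence Intervals, with Uniformly Valid Wild Bootstrap Inference for Heteroscedastic Quantile Regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study confidence intervals for the individual coefficients of a heteroscedastic quantile regression in which some coefficients may be zero. Intervals built on penalized estimators can be shorter than those of the full model, but they are not valid uniformly in the parameter, and for a single coefficient no valid interval improves on the usual one. We prove that this changes as soon as three coefficients are reported. For a normal vector with any known covariance matrix, we construct intervals that each have exact coverage at every parameter value and whose average length, in standard errors, is smaller than usual for *every* observation. For one or two coefficients no improvement exists, even in expectation. The $t$ intervals of the normal linear model are dominated in the same way. With many weakly correlated coefficients, a version based on the $L_1$ penalty keeps both guarantees. At sparse vectors it asymptotically attains the smallest expected length that valid intervals can have, which is 85% of the usual length at the 95% level. Combined with a wild residual bootstrap, the construction gives quantile regression intervals that are asymptotically exact uniformly in the coefficients, are shorter on average than the full-model intervals in every sample, and require no density estimate.

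## 1 Introduction

Let $Y_i=x_i^T\beta_0+\epsilon_i$ $(i=1,\ldots,n)$, where the design points $x_i=(1,x_{i1},\ldots,x_{ip})^T$ are fixed and the errors are independent with $\tau$th quantile zero. Each error may have its own density. The quantile regression estimator (Koenker and Bassett, 1978; Koenker, 2005) supplies an interval for each of the $p$ slopes. When many slopes are thought to be zero or small, one would like to use this to shorten the intervals.

Wang, Van Keilegom and Maidman (2018) pursued this aim by applying the wild residual bootstrap of Feng, He and Hu (2011) to lasso and adaptive lasso quantile regression, following the work of Chatterjee and Lahiri (2011) on least squares. Their intervals are shorter in simulations than those of the full model. Their consistency theorems hold for each fixed $\beta_0$ and, as they point out, not uniformly.

Existing theory suggests that uniform validity and shorter intervals are incompatible. Valid confidence sets based on sparse estimators must be large (Pötscher, 2009), and valid intervals centred at lasso-type estimators are longer than the usual ones (Pötscher and Schneider, 2010). The usual interval for one coefficient is admissible (Joshi, 1969; Kabaila, Giri and Leeb, 2010). Debiased quantile regression (Belloni, Chernozhukov and Kato, 2019; Giessing and Wang, 2023) obtains validity by removing the shrinkage.

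Known gains from shrinkage come with qualifications. Improved confidence sets for a normal mean vector (Joshi, 1967; Hwang and Casella, 1982; Tseng and Brown, 1997) concern joint coverage and volume. Empirical Bayes intervals (Morris, 1983; Armstrong, Kolesár and Plagborg-Møller, 2022) cover only on average over the coefficients. The intervals of Pratt (1961, 1963) and Kabaila and Giri (2009) are shorter near a chosen point and longer elsewhere.

The closest work is that of Yu and Hoff (2018), Hoff and Yu (2019) and Sengupta and Janson (2024). They obtain exact coverage for each coefficient by inverting biased tests whose direction is learned from the rest of the data. Their intervals are shorter under a random-effects model or under sparsity. To our knowledge, it has not been shown that any such method is as short as the usual intervals at all parameter values.

We prove that the usual intervals can be improved at every parameter value if and only if at least three are reported. Each interval keeps its nominal coverage, and the average length decreases for every data set. We then determine the largest possible gain under sparsity and show that this guarantee does not prevent us from attaining it. The results are exact in the Gaussian limit of the regression problem, and the wild bootstrap carries them over to quantile regression.

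## 2 Intervals that are shorter in every sample

### 2.1 Quantile regression and its Gaussian limit

Let $\bar\beta$ be the lexicographically smallest minimizer of $\sum_i\rho_\tau(Y_i-x_i^T\beta)$, where $\rho_\tau(u)=u\{\tau-I(u<0)\}$. Let $\bar\beta^*$ be the same estimator computed from
$$Y_i^*=x_i^T\bar\beta+r_i|Y_i-x_i^T\bar\beta|\qquad(i=1,\ldots,n).$$
The weights $r_i$ are independent, and equal $-2\tau$ with probability $\tau$ and $2(1-\tau)$ otherwise. We keep $p$ fixed as $n\to\infty$ and use only the following property.

*Condition 1.* For a positive definite matrix $V$, $n^{1/2}(\bar\beta-\beta_0)\to N(0,V)$ in distribution. The conditional law of $n^{1/2}(\bar\beta^*-\bar\beta)$ converges weakly to the same limit, in probability.

Condition 1 is the conclusion of Koenker (2005, Theorem 4.1) and Feng, He and Hu (2011) under their regularity conditions, which allow heteroscedastic errors. By equivariance, neither law depends on $\beta_0$.

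In the limit, the $t$-ratios of the slopes follow the model
$$T\sim N_p(\theta,R),\qquad\theta\in\mathbb R^p,\tag{1}$$
where $R$ is a known positive definite correlation matrix with columns $v_1,\ldots,v_p$. Fix $\alpha\in(0,1/2]$, let $\Phi$ and $\phi$ be the standard normal distribution function and density, and put $z=\Phi^{-1}(1-\alpha/2)$.

Confidence sets $C_1,\ldots,C_p$ are called *valid* if $\mathrm{pr}_\theta(\theta_j\in C_j)\ge1-\alpha$ for all $j$ and all $\theta$. Writing $|C_j|$ for Lebesgue measure, we define their average length relative to the usual intervals $T_j\pm z$ by
$$\mathcal L(T)=\frac1{2zp}\sum_{j=1}^p|C_j|.$$

Let $k(u)$ be the $(1-\alpha)$th quantile of $|Z-u|$, where $Z\sim N(0,1)$. Given functions $u_1,\ldots,u_p$ on $\mathbb R^p$, which we call a *shift*, define
$$C_j=\big\{t:\ |T_j-t-u_j(y)|\le k\{u_j(y)\},\quad y=T+(t-T_j)v_j\big\}.\tag{2}$$
The vector $y$ is the estimate of $\theta$ under the restriction $\theta_j=t$. If $u_j$ is the derivative of a penalty along $v_j$, then $T_j-t-u_j(y)$ is a penalized score. Thus (2) inverts a penalized score test.

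**Lemma 1.** *In model (1), every measurable shift gives $\mathrm{pr}_\theta(\theta_j\in C_j)=1-\alpha$ for all $j$ and $\theta$.*

Indeed, at $t=\theta_j$ the vector $y$ is uncorrelated with $T_j$ and hence independent of it, so we may condition on $y$. This is the argument of Pratt (1963) and Hoff and Yu (2019). What is new here is the choice of shift and the control of length.

For $p\ge3$, put $\gamma=z/(1+z)$ and consider the shift
$$u_j(y)=\frac{\gamma(p-2)(R^{-1}y)_j}{B(p-2)+\|R^{-1}y\|^2}.\tag{3}$$

**Theorem 1.** *Let $p\ge3$, and let $B$ be sufficiently large, depending only on $\alpha$. For every $R$ and every $T\in\mathbb R^p$, each set $C_j$ given by (2) and (3) is an interval containing $T_j$, and*
$$\mathcal L(T)\le1-\frac{\gamma(p-2)^2}{4p\{B(p-2)+\|R^{-1}T\|^2\}}<1.$$

**Remark 1.** For a small shift, $|C_j|\approx2z+z(u_j^2-2D_ju_j)$, where $D_j$ is the derivative along $v_j$. In the coordinates $R^{-1}y$, moving along $v_j$ changes only the $j$th entry. The sum of the corrections is then the differential expression that governs the risk of the James–Stein estimator (James and Stein, 1961; Stein, 1981), whatever the correlation.

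**Remark 2.** Apply Theorem 1 with $\alpha/p$ in place of $\alpha$. By the inequality of arithmetic and geometric means, the resulting rectangle always has smaller volume than the Bonferroni rectangle, and it has the same coverage guarantee.

The phenomenon persists in finite samples when the variance is unknown.

**Proposition 1.** *Consider a normal linear model of full rank with unknown variance and at least one residual degree of freedom. For any $p\ge3$ coefficients and any positive weights, there are intervals with the following properties. Each has coverage exactly $1-\alpha$ at all parameter values. Their weighted total length is smaller than that of the usual $t$ intervals for every sample with nonzero residual sum of squares.*

### 2.2 A wild bootstrap procedure and its validity

For quantile regression we proceed in three steps.

1. For a vector $a$, let $\hat s(a)$ be the bootstrap interquartile range of $n^{1/2}a^T(\bar\beta^*-\bar\beta)$, divided by $2\Phi^{-1}(3/4)$. With $e_j$ the coordinate vectors, put $\hat V_{jl}=\{\hat s(e_j+e_l)^2-\hat s(e_j-e_l)^2\}/4$ for $j,l=1,\ldots,p$. Replace $\hat V$ by the identity if it is not positive definite.
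2. Let $\hat\sigma_j^2=\hat V_{jj}$, let $\hat R$ be the correlation matrix of $\hat V$, and put $T_j=n^{1/2}\bar\beta_j/\hat\sigma_j$.
3. Compute $C_j$ from (2) with $\hat R$ in place of $R$, and report $I_j=n^{-1/2}\hat\sigma_jC_j$.

The zero shift gives the full-model intervals $\bar\beta_j\pm zn^{-1/2}\hat\sigma_j$. Hence $\mathcal L(T)$ is the average ratio of the new lengths to the full-model lengths.

**Theorem 2.** *Suppose that Condition 1 holds, $p\ge3$, and the shift is that of Theorem 1. Then $\mathcal L(T)<1$ in every sample, and*
$$\lim_{n\to\infty}\ \sup_{\beta_0\in\mathbb R^{p+1}}\ \max_{1\le j\le p}\big|\mathrm{pr}(\beta_{0j}\in I_j)-(1-\alpha)\big|=0.\tag{4}$$

**Remark 3.** No lower bound on the nonzero coefficients is imposed. There is no conflict with the impossibility of estimating the law of a shrinkage estimator uniformly, because (2) uses only the null law of the score.

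**Remark 4.** The value of $B$ produced by the proof is large, so the gain guaranteed by Theorem 1 is small. That theorem settles whether an improvement exists. The next section determines how large it can be.

## 3 Modified procedure with an $L_1$ penalty

Write $z_1=\Phi^{-1}(1-\alpha)$ and
$$\kappa_\alpha=\{(1-\alpha)z_1+\phi(z_1)\}/z.$$
For $\alpha=0.10,\ 0.05$ and $0.01$, this equals $0.81,\ 0.85$ and $0.90$. Section 4 shows that $E_\theta\mathcal L\ge\kappa_\alpha$ for all valid procedures and all $\theta$.

We measure dependence by $\omega=(\|R\|/p)^{1/2}$, where $\|R\|$ is the largest eigenvalue of $R$. For $y\in\mathbb R^p$, let $P_y$ be the empirical distribution of its entries. Let $r(y)$ be the root mean square of the $\lceil p/2\rceil$ entries that are smallest in absolute value. For distributions on $[-\infty,\infty]$, identified with their distribution functions, put
$$d(P,F)=\int\frac{|P(x)-F(x)|}{1+x^2}\,dx.$$

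Let $H(t)=\max\{-1,\min(1,t)\}$ and $A=8(1+z)/z$. The function $t\mapsto\lambda H(A\lambda t)$ is the derivative of the penalty $\lambda|t|$ with its corner rounded. We use the shift
$$u_j(y)=\lambda(y)H\{A\lambda(y)y_j\},\qquad\lambda(y)=\max\left[\frac1{3A\{z+2+r(y)\}},\ \log\frac{\delta}{d(P_y,\Phi)+\omega^{1/2}}\right].\tag{5}$$
The first term in $\lambda(y)$ provides a margin of safety. The second makes the penalty large when most $t$-ratios look like noise.

**Theorem 3.** *There are $\delta,\omega_0>0$, depending only on $\alpha$, such that the shift (5) has the following properties.*

*(i) If $\omega\le\omega_0$, then for every $T$ the sets $C_j$ are intervals and $\mathcal L(T)<1$.*

*(ii) For every $\eta>0$ there is $\omega_1\in(0,\omega_0)$ such that, in model (1), $E_\theta\mathcal L\le\kappa_\alpha+\eta$ whenever $\theta$ has at most $q$ nonzero entries and $\omega+q/p<\omega_1$.*

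*(iii) Suppose that Condition 1 holds and that the limiting correlation matrix has $\omega<\omega_0$. In Step 3, use (5) if $\|\hat R\|\le p\omega_0^2$ and (3) otherwise. Then $\mathcal L(T)<1$ in every sample, and (4) holds. If $\omega+q/p<\omega_1$, then also $\limsup_n\sup E\mathcal L\le\kappa_\alpha+\eta$, where the supremum is over all $\beta_0$ with at most $q$ nonzero slopes.*

The procedure does not use $q$, and the nonzero coefficients may be of any size.

If we allow confidence sets that need not be intervals, we can adapt to a general profile of coefficients, in the compound sense of Robbins (1951). For a distribution $G$ on $[-\infty,\infty]$, let $F_G$ be the law of a draw from $G$ plus independent standard normal noise. Define
$$g_P(t,u)=P\big([t+u-k(u),\ t+u+k(u)]\big),\qquad L(G)=\frac1{2z}\int\inf_ug_{F_G}(t,u)\,dt+G(\{\pm\infty\}).$$
For example, if $G$ has mass $1-\varepsilon$ at zero and $\varepsilon$ at infinity, then $L(G)=(1-\varepsilon)\kappa_\alpha+\varepsilon$.

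**Theorem 4.** *For each integer $M\ge z+2$ there are $\omega_M>0$ and a shift whose sets satisfy $\mathcal L_M(T)<1$ for every $T$ whenever $\omega\le\omega_M$. Suppose that $p\to\infty$ in model (1), $\omega\to0$, and $P_\theta\to G$ weakly on $[-\infty,\infty]$, with $G(\mathbb R)\ge2/3$. Then*
$$\limsup_{M\to\infty}\ \limsup_{p\to\infty}E_\theta\mathcal L_M\le L(G).$$

## 4 Limits of the improvement

In this section the sets may be randomized. We require only that $\mathrm{pr}(t\in C_j\mid T=x)$ be measurable in $(t,x)$.

**Theorem 5.** *Let $C_1,\ldots,C_p$ be valid in model (1).*

*(i) Let $J$ consist of one or two indices. If $\sum_{j\in J}E_\theta|C_j|\le2z|J|$ for all $\theta$, then equality holds for all $\theta$.*

*(ii) For all $j$ and $\theta$, $E_\theta|C_j|\ge2z\kappa_\alpha$.*

*(iii) If $R$ is the identity and the $\theta_j$ are drawn independently from a distribution $G$ on $\mathbb R$, then $E\mathcal L\ge L(G)$.*

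Part (i) shows that the dimension three in Theorem 1 is sharp, however many other coefficients the model contains. It also shows that some individual intervals must sometimes be longer than usual. Parts (ii) and (iii) follow from Pratt's (1961) identity for expected length. They show that Theorem 3 is sharp, and that Theorem 4 is sharp for uncorrelated estimates and $G$ on $\mathbb R$.

**Remark 5.** With asymmetric Laplace errors, $\bar\beta$ is the maximum likelihood estimator and the regression model is locally asymptotically normal with information $V^{-1}$. The proof of (ii), combined with Fatou's lemma, then applies to every procedure that satisfies (4). Thus sparsity can shorten uniformly valid 95% intervals by about 15% and no more. In particular, such intervals cannot shrink to a point at the zero coefficients, as the adaptive lasso bootstrap intervals do.

**Remark 6.** The results of Section 3 require many coefficients, and we have not optimized their constants. We report no simulations, and the size of the gain for moderate $p$ remains to be studied.

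## Appendix: Proofs of Theorems 1–5 and Proposition 1

Unless stated otherwise, $C$ denotes a constant that depends only on $\alpha$ and may change from line to line.

Differentiating $\Phi(u+k)-\Phi(u-k)=1-\alpha$ gives $k'(u)=\tanh\{uk(u)\}$. Hence $k$ is even, $k(u)\le z+|u|$, and both functions $u\pm k(u)$ are increasing and 2-Lipschitz. Also $|k'(u)|\le\min\{1,|u|(z+|u|)\}\le(1+z)|u|$, so
$$k(u)\le z+(1+z)u^2/2.\tag{A1}$$
Since $\alpha\le1/2$, we have $k(u)>|u|$.

With $s=t-T_j$ and $u(s)=u_j(T+sv_j)$, the set $C_j-T_j$ equals
$$S(u)=\{s:\ |s+u(s)|\le k\{u(s)\}\}.$$
If $|u|\le\lambda$, then $S(u)\subset[-z-2\lambda,\ z+2\lambda]$.

**Lemma A1.** *Let $u$ be continuous, with all difference quotients at least $-1/4$. Then $S(u)$ is an interval $[s_-,s_+]$ containing zero, $|s_\pm|\le2z+4|u(0)|$, and*
$$|S(u)|=\frac{k\{u(s_+)\}+k\{u(s_-)\}}{1+\mu},\qquad\mu=\frac{u(s_+)-u(s_-)}{s_+-s_-}.\tag{A2}$$
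*If $\tilde u$ is continuous and nondecreasing, and $|u-\tilde u|\le e$ on $S(u)$, then $|S(u)|\le|S(\tilde u)|+4e$.*

*Proof.* The functions $f_\pm(s)=s+u(s)\pm k\{u(s)\}$ have difference quotients at least $1/2$. They satisfy $f_-(0)<0<f_+(0)$ and $|f_\pm(0)|\le z+2|u(0)|$. The set is $\{f_-\le0\le f_+\}$, so its endpoints solve $f_\mp(s_\pm)=0$. This gives the bound on $s_\pm$, and subtracting the two equations gives (A2).

The corresponding functions for $\tilde u$ have difference quotients at least one, and they differ from $f_\pm$ by at most $2e$ on $S(u)$. Each endpoint therefore moves by at most $2e$. $\square$

**Proof of Theorem 1.** Put $\nu=p-2$, so that $p\le3\nu$. Let $\xi=R^{-1}T$, $Q=B\nu+\|\xi\|^2$ and $a=\gamma\nu/Q\le1/B$. Since $R^{-1}(T+sv_j)=\xi+se_j$, the shift along the $j$th line is
$$u(s)=\frac{\gamma\nu(\xi_j+s)}{Q_j(s)},\qquad Q_j(s)=B\nu+\|\xi+se_j\|^2.$$
Its derivative is
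$$u'(s)=\frac{\gamma\nu}{Q_j(s)}\left\{1-\frac{2(\xi_j+s)^2}{Q_j(s)}\right\}.$$
Thus $|u'(s)|\le\gamma\nu/Q_j(s)\le1/B$, and Lemma A1 applies for $B\ge4$. It shows that $C_j$ is an interval containing $T_j$, on which $|s|\le b_j=2z+4|\xi_j|/B$.

Put $\varepsilon=B^{-1/2}$. Then
$$\sum_jb_j^2\le8z^2p+32\|\xi\|^2/B^2\le C\varepsilon^2Q.$$
It follows that $|Q_j(s)/Q-1|\le C\varepsilon$ for $|s|\le b_j$, and that $\sum_j(|\xi_j|+b_j)^2\le(1+C\varepsilon)Q$.

Let $\mu_j$ be the average slope in (A2), and let $m_j$ be the maximum of $|u|$ on the $j$th interval. For small $\varepsilon$, the preceding bounds give
$$\sum_j\mu_j\ge a\{(1-C\varepsilon)p-2(1+C\varepsilon)\}\ge(1-C\varepsilon)a\nu,$$
$$\sum_j\mu_j^2\le Cpa^2\le C\varepsilon a\nu,\qquad\sum_jm_j^2\le(1+C\varepsilon)a^2Q=(1+C\varepsilon)\gamma a\nu.$$
By (A1), (A2) and the inequality $(1+\mu)^{-1}\le1-\mu+2\mu^2$ for $\mu\ge-1/2$,
$$|C_j|\le2z(1-\mu_j+2\mu_j^2)+(1+C\varepsilon)(1+z)m_j^2.$$
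Summing over $j$ and using $(1+z)\gamma=z$, we obtain
$$\sum_j|C_j|\le2zp-(z-C\varepsilon)a\nu.$$
For large $B$, the right side is at most $2zp-za\nu/2$, which is the assertion. $\square$

**Proof of Proposition 1.** After rescaling, the estimates satisfy $T\sim N_p(\theta,\sigma^2R)$, and $m\hat\sigma^2/\sigma^2\sim\chi^2_m$ independently of $T$. Let $w_j$ be the rescaled weights. In this proof $z$ and $k$ refer to the $t_m$ distribution, and constants may depend on $\alpha$, $m$, $p$ and the weights. The function $k$ is again even, smooth and 1-Lipschitz.

For $c>0$ and $b\ge1$, define
$$h_j(y)=\frac{c\,y_j/w_j}{Q(y)},\qquad Q(y)=b+\sum_ly_l^2/w_l.$$
Derivatives of $h_j$ of order $i\le2$ are $O(cQ^{-(i+1)/2})$, and
$$\sum_jw_j\,\partial_jh_j\ge c(p-2)/Q.$$

Put $\xi=R^{-1}T/\hat\sigma$, $\varrho(s)=(m+s^2)^{-1/2}$, $y(s)=\varrho(s)(\xi+se_j)$ and $u(s)=h_j\{y(s)\}$. The confidence set is $T_j+\hat\sigma S(u)$. At $s=(\theta_j-T_j)/\hat\sigma$,
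$$y(s)=\frac{R^{-1}\{T+(\theta_j-T_j)v_j\}}{\{m\hat\sigma^2+(T_j-\theta_j)^2\}^{1/2}}.$$
The numerator, the denominator and $s$ are mutually independent, and $s$ has the $t_m$ distribution. The coverage is therefore exactly $1-\alpha$.

Since $y'=(\varrho'/\varrho)y+\varrho e_j$ with $|\varrho'/\varrho|\le1$, we have $|u|+|u'|\le CcQ\{y(s)\}^{-1/2}$. For small $c$, the argument of Lemma A1 shows that $S(u)$ is an interval. Its endpoints satisfy $s_\pm=\pm k\{u(s_\pm)\}-u(s_\pm)$ and lie in $[-z-2,z+2]$. On this range, $Q\{y(s)\}$ is comparable to $Q_0=Q\{\varrho(z)\xi\}$. Hence
$$s_\pm=\pm z+O(cQ_0^{-1/2}),\qquad u(s_\pm)=u(\pm z)+O(c^2/Q_0),\qquad k\{u(s_\pm)\}=z+O(c^2/Q_0).$$
Because $\varrho(z)=\varrho(-z)$, a Taylor expansion of $u(z)-u(-z)$ gives
$$|S(u)|=2z-2z\varrho(z)\,\partial_jh_j\{\varrho(z)\xi\}+O(c^2Q_0^{-1}+cQ_0^{-3/2}).$$
The weighted sum of the differences $|S(u)|-2z$ is thus at most
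$$-(c/Q_0)\{2z\varrho(z)(p-2)-Cc-Cb^{-1/2}\}.$$
This is negative for small $c$ and large $b$. $\square$

**Proof of Theorem 2.** Theorem 1 holds for every pair $(T,R)$, so it gives the statement about length.

For (4), we use only that $u_j$ extends continuously, jointly in $y\in[-\infty,\infty]^p$ and $R$. The shift (3) has this property, since it tends to zero as $\|y\|\to\infty$.

Put $Z_{nl}=n^{1/2}(\bar\beta_l-\beta_{0l})/\hat\sigma_l$. The joint law of $(Z_n,\hat V)$ does not depend on $\beta_0$. By Condition 1, $\hat V$ is consistent for the slope block of $V$, and $Z_n\to Z\sim N_p(0,R)$ in distribution.

Take any sequence of parameters $\beta_0$. Along a subsequence, $\theta_{nl}=n^{1/2}\beta_{0l}/\hat\sigma_l$ converges in probability to a constant $\theta_l\in[-\infty,\infty]$ for each $l$. The event $\beta_{0j}\in I_j$ is
$$|Z_{nj}-U_n|\le k(U_n),\qquad U_n=u_j(\theta_n+Z_n-Z_{nj}\hat v_j),$$
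with the shift computed from $\hat R$. By continuous mapping, $(Z_{nj},U_n)\to(Z_j,U)$ in distribution, where $U=u_j(\theta+Z-Z_jv_j)$ is independent of $Z_j$. The limiting event has probability $1-\alpha$, and its boundary has probability zero. Since the sequence of parameters was arbitrary, (4) follows. $\square$

Three more lemmas are needed for Section 3.

**Lemma A2.** *For all $G$ and $t$, the function $u\mapsto g_{F_G}(t,u)$ is 1-Lipschitz and quasi-convex. For $F_G=\Phi$ and $t\ne0$, it decreases to $\Phi(z_1-|t|)$ as $u\,\mathrm{sign}(t)$ increases to infinity.*

*Proof.* Let $f$ be the density of $F_G$ on $\mathbb R$. The ratio $\Lambda(s)=f(t+s)/\phi(s)$ is a mixture of exponentials, and hence is convex. Put $a=u-k(u)$ and $b=u+k(u)$. Since $\phi(a)a'=\phi(b)b'$,
$$\partial_ug=f(t+b)b'-f(t+a)a'=\phi(b)b'\{\Lambda(b)-\Lambda(a)\}.$$
The first expression is bounded by $2\phi(0)<1$ in absolute value. The secant slope of $\Lambda$ over $[a,b]$ is nondecreasing in $u$, which gives quasi-convexity.

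For $F_G=\Phi$, we have $\Lambda(s)=\exp(-ts-t^2/2)$, which is monotone. Finally, $a\to-z_1$ and $b\to\infty$ as $u\to\infty$, and the case $u\to-\infty$ is symmetric. $\square$

**Lemma A3.** *In model (1), $E_\theta\,d(P_T,F_{P_\theta})\le\pi\omega/2$.*

*Proof.* Fix $x$, and expand $I(T_j\le x)$ in orthonormal Hermite polynomials of $T_j-\theta_j$, with coefficients $c_{ji}$. Then
$$\mathrm{var}\{P_T(x)\}=p^{-2}\sum_{i\ge1}\sum_{j,l}c_{ji}c_{li}R_{jl}^i.$$
By Schur's inequality, every entrywise power of $R$ has norm at most $\|R\|$. The variance is therefore at most $\omega^2/4$. Since $E\{P_T(x)\}=F_{P_\theta}(x)$, integration over $x$ gives the result. $\square$

We have $\|v_j\|^2\le\|R\|$, and $r$ is a minimum of functions that are $(2/p)^{1/2}$-Lipschitz. Hence, for $y'=y+sv_j$,
$$|r(y')-r(y)|\le2^{1/2}\omega|s|,\qquad d(P_{y'},P_y)\le\omega|s|.\tag{A3}$$

Let $\ell_\lambda(x)$ be the length of the interval obtained at $T_j=x$ from the shift $t\mapsto\lambda H(A\lambda t)$ with a constant $\lambda$. This shift is nondecreasing in $t$ and 2-Lipschitz in $\lambda$. For a shift $\lambda(y)H\{A\lambda(y)y_j\}$ that satisfies the hypothesis of Lemma A1, we therefore have
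$$|C_j|\le\ell_{\lambda(T)}(T_j)+8\sup_{s\in C_j-T_j}|\lambda(T+sv_j)-\lambda(T)|.\tag{A4}$$

**Lemma A4.** *Let $b\ge z+2$ and $\lambda_b(y)=1/[3A\{b+r(y)\}]$. If $\omega$ is smaller than a constant depending only on $\alpha$, then the shift $u_j^0(y)=\lambda_b(y)H\{A\lambda_b(y)y_j\}$ gives intervals with*
$$p^{-1}\sum_j|C_j|\le2z-\lambda_b(T)^2\qquad\text{for every }T.$$

*Proof.* Let $m\ge z+2$ and $\lambda=1/(3Am)$. By (A1) and (A2), $\ell_\lambda(x)\le2z+(1+z)\lambda^2$ for all $x$. If $|x|\le2m$, the interval lies in $|t|\le3m$, where the shift has slope $A\lambda^2\le1$. Since $(1+\mu)^{-1}\le1-\mu/2$ for $\mu\in[0,1]$ and $zA=8(1+z)$,
$$\ell_\lambda(x)\le2z+(1+z)\lambda^2\{1-8I(|x|\le2m)\}.\tag{A5}$$

Now take $m=b+r(T)$. By Markov's inequality, at least $p/4$ of the entries of $T$ satisfy $|T_j|\le2m$. Thus the average of $\ell_\lambda(T_j)$ is at most $2z-(1+z)\lambda^2$.

By (A3), $\lambda_b$ is $\omega$-Lipschitz along each line, so Lemma A1 applies. On the range $|s|\le z+2$, which contains $C_j-T_j$, it changes by at most $C\omega\lambda^2$. The result follows from (A4) once $C\omega\le z$. $\square$

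**Proof of Theorem 3.** Take $\delta\le1$ and $\omega\le1/64$. Then $\lambda(y)\le\log(1/\omega)$, so $C_j-T_j$ lies in $|s|\le s_0=z+2\log(1/\omega)$. By (A3), $\lambda$ is $\omega^{1/2}$-Lipschitz along each line. The shift therefore has difference quotients at least $-2\omega^{1/2}\ge-1/4$, and the sets are intervals. Write $D=d(P_T,\Phi)$.

First suppose that $D\ge2\delta$. If $\omega s_0\le\delta$, the logarithm in (5) is negative for all $|s|\le s_0$. The intervals then coincide with those of Lemma A4 with $b=z+2$, so $\mathcal L(T)<1$.

Next suppose that $D<2\delta$. For small $\delta$, more than half of the $T_j$ lie in $[-2,2]$, so $r(T)\le2$. Hence
$$\lambda_0\le\lambda(T)\le\max\{1,\log(1/D)\},\qquad\lambda_0=1/\{3A(z+4)\}.$$
For a constant $\lambda$, both endpoints of the interval are nondecreasing 1-Lipschitz functions of $x$. Thus $\ell_\lambda$ is 1-Lipschitz. It is constant for $|x|\ge1/(A\lambda)+z+2\lambda$. Integration by parts gives, for $\lambda\ge\lambda_0$,
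$$\Big|p^{-1}\sum_j\ell_\lambda(T_j)-K(\lambda)\Big|\le C(1+\lambda^2)D,$$
where
$$K(\lambda)=\int\ell_\lambda\,d\Phi=\int g_\Phi\{t,\lambda H(A\lambda t)\}\,dt.$$
Combining this with (A4), we obtain
$$2z\mathcal L(T)\le K\{\lambda(T)\}+CD(1+\log^2D)+8\omega^{1/2}s_0.\tag{A6}$$
By Lemma A2, $K$ is nonincreasing. By (A5), $K(\lambda_0)\le2z-(1+z)\lambda_0^2$. Choosing first $\delta$ and then $\omega_0$ small makes the right side of (A6) less than $2z$. This proves (i).

By Lemma A2 and monotone convergence, as $\lambda\to\infty$,
$$K(\lambda)\to\int\Phi(z_1-|t|)\,dt=2z\kappa_\alpha.$$
Moreover, $\lambda(T)\to\infty$ as $D+\omega\to0$. Thus (A6) gives $\mathcal L(T)\le\kappa_\alpha+\eta/2$ whenever $D$ and $\omega$ are small enough.

The vectors $T$ and $Z=T-\theta$ differ in at most $q$ entries, so $D\le d(P_Z,\Phi)+\pi q/p$. Lemma A3 gives $E(D)\le\pi(\omega+q/p)$. Since $\mathcal L<1$ always, Markov's inequality proves (ii).

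For (iii), the bound on length follows from (i) and Theorem 1. The shift (5) is used with probability tending to one. It extends continuously to $[-\infty,\infty]^p$, because $\lambda(y)$ does and $|u_j|\le\lambda(y)$. The proof of Theorem 2 therefore gives (4).

Finally, $D\le d(P_{Z_n},\Phi)+\pi q/p$. The law of the bounded variable $d(P_{Z_n},\Phi)$ does not depend on $\beta_0$, and converges to that of $d(P_Z,\Phi)$. Since also $\hat R\to R$ in probability, the argument for (ii) applies. $\square$

**Proof of Theorem 4.** Let $\mathcal F=\{F_G:G([-M,M])\ge3/5\}$. For constants $U\ge1$ and $\varepsilon,\delta>0$, define
$$\hat u(t,P)=\frac{\int_{-U}^Uu\,e^{-g_P(t,u)/\varepsilon}\,du}{\int_{-U}^Ue^{-g_P(t,u)/\varepsilon}\,du},$$
$$\chi(t,P)=\min\{1,(M+1-|t|)_+\}\,\min[1,\{2-d(P,\mathcal F)/\delta\}_+].$$
The shift is $u_j=(1-\chi)u_j^0+\chi\hat u$. Here $\chi$ and $\hat u$ are evaluated at $(y_j,P_y)$, and $u_j^0$ is the shift of Lemma A4 with $b=M$. Put $\lambda_*=1/\{3A(2M+2)\}$ and $\zeta=\lambda_*^2/(8M+8)$.

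*Step 1: choice of constants.* We choose $U$, $\varepsilon$ and $\delta$, in this order, so that
$$g_F\{t,\hat u(t,P)\}\le\inf_ug_F(t,u)+\zeta\qquad\text{if }F\in\mathcal F,\ d(P,F)\le3\delta,\ |t|\le M+1.\tag{A7}$$

As $u$ increases beyond $U$, the upper endpoint $u+k(u)$ increases, and the lower endpoint moves by an amount that tends to zero as $U\to\infty$. The case $u<-U$ is symmetric. For large $U$, the minimum $g_*$ of $g_F(t,\cdot)$ over $[-U,U]$ is therefore within $\zeta/4$ of the infimum.

By Lemma A2, the set $\{|u|\le U:g_F(t,u)\le g_*+\zeta/4\}$ is an interval. The probability measure that defines $\hat u(t,F)$ gives its complement mass at most $(16U/\zeta)e^{-\zeta/(8\varepsilon)}$. For small $\varepsilon$, $\hat u(t,F)$ is thus within $\zeta/4$ of this interval.

The derivatives of $u\pm k(u)$ are bounded away from zero on $[-U,U]$. Hence $\int_{-U}^U|g_P-g_{P'}|\,du\le C_{M,U}\,d(P,P')$, and $\hat u(t,\cdot)$ is Lipschitz for $d$. Taking $\delta$ small gives (A7).

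*Step 2: the bound for every $T$.* Only $|s|\le z+2U$ can belong to $C_j-T_j$. If $d(P_T,\mathcal F)\ge3\delta$ and $\omega(z+2U)\le\delta$, then $\chi=0$ on this range, and Lemma A4 applies.

Otherwise, take $F\in\mathcal F$ with $d(P_T,F)\le3\delta$. Since $F$ has a bounded density, $P_T(x)-F(x)=O(\delta^{1/2})$ uniformly on bounded sets. Also $F([-M-2,M+2])>0.57$. For small $\delta$, it follows that $r(T)\le M+2$, so $\lambda_M(T)\ge\lambda_*$.

Let $N(t)$ and $N^0(t)$ be the fractions of indices $j$ with $t\in C_j$, under the shifts $u$ and $u^0$ respectively. They agree for $|t|\ge M+1$. For $|t|\le M+1$, let $\tilde u(t)$ and $\tilde u^0(t)$ be the two shifts at $y_j=t$, with $P_y$ and $r(y)$ replaced by $P_T$ and $r(T)$.

Only indices with $|T_j-t|\le z+2U$ contribute to $N(t)$ and $N^0(t)$. For these, (A3) shows that the replacement changes the shifts by at most $C_{M,U,\varepsilon,\delta}\,\omega$. Reducing first $\delta$ and then $\omega$, we obtain
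$$|N(t)-g_F\{t,\tilde u(t)\}|\le\zeta,\qquad|N^0(t)-g_F\{t,\tilde u^0(t)\}|\le\zeta.\tag{A8}$$
Now $\tilde u(t)$ lies between $\tilde u^0(t)$ and $\hat u(t,P_T)$. Quasi-convexity, (A7) and (A8) give $N(t)\le N^0(t)+3\zeta$. By Lemma A4,
$$2z\mathcal L_M(T)=\int N(t)\,dt\le2z-\lambda_*^2+3\zeta(2M+2)<2z.$$

*Step 3: the limit.* For large $M$, $F_G\in\mathcal F$. By Lemma A3, $d(P_T,F_G)\to0$ in probability. With probability tending to one, we may therefore take $F=F_G$ in Step 2, and $\chi(t,P_T)=1$ for $|t|\le M$.

For such $t$, (A7) and (A8) give $N(t)\le\inf_ug_{F_G}(t,u)+2\zeta$. The intervals of Lemma A4 have length at most $2z+4/M$, and they meet $\{|t|>M\}$ only if $|T_j|\ge M-z-2$. Since $\mathcal L_M<1$,
$$\limsup_{p}\,2zE_\theta\mathcal L_M\le\int\inf_ug_{F_G}(t,u)\,dt+(2z+4/M)F_G(\{|x|\ge M-z-2\})+CM\zeta.$$
As $M\to\infty$, the right side tends to $2zL(G)$. $\square$

**Proof of Theorem 5.** For (i), we use the method of Blyth (1951), with priors of the kind that express recurrence in the plane (Brown, 1971).

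The residual of $T_{J^c}$ after regression on $T_J$ is independent of $T_J$, and its mean is a free parameter. Once that mean is fixed, the residual acts only as a randomizer. We may therefore assume that $p=|J|\le2$. In this proof, constants may depend on $R$.

Let $\psi_j(t,x)=\mathrm{pr}(t\in C_j\mid T=x)$ and $\psi_j^0(t,x)=I(|t-x_j|\le z)$. Write $\langle x\rangle=(1+\|x\|^2)^{1/2}$. For small $\delta>0$, put $N=\delta^{-1/\delta}$ and
$$w(x)=\langle x\rangle^{-\delta}e^{-\langle x\rangle/N},\qquad\varepsilon(x)=\delta/\langle x\rangle+1/N.$$
Then $\|\nabla\log w\|\le\varepsilon\le2$ and $\varepsilon(x+v)\le(1+\|v\|)\varepsilon(x)$. It follows that
$$|w(x+v)/w(x)-1|\le\|v\|(1+\|v\|)e^{2\|v\|}\varepsilon(x).\tag{A9}$$

With $Z\sim N_p(0,R)$, define
$$m(x)=E\,w(x+Z),\qquad m_j(t,x)=\phi(t-x_j)\,E\{w(x+Z)\mid Z_j=t-x_j\}.$$
Under the finite prior $w$, these are the densities of $T$ and of $(\theta_j,T)$. Integrating the assumed bound on length and the coverage constraints against $w$ gives
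$$\sum_j\iint(\psi_j-\psi_j^0)\{m-m_j/\phi(z)\}\,dt\,dx\le0.\tag{A10}$$

Let $h(s)=1-\phi(s)/\phi(z)$. By (A9), uniformly in $t$,
$$|m-m_j/\phi(z)-w(x)h(t-x_j)|\le Cw(x)\varepsilon(x).$$
The function $h(t-x_j)$ is negative inside the usual interval and positive outside it. Hence $(\psi_j-\psi_j^0)h=|\psi_j-\psi_j^0|\,|h|$. As $|\psi_j-\psi_j^0|\le1$, (A10) implies
$$\frac12\sum_j\iint w\,|\psi_j-\psi_j^0|\,|h|\,dt\,dx\le p\iint w\,(C\varepsilon-|h|/2)_+\,dt\,dx\le C\int w\varepsilon^2\,dx.$$
The last step uses that $\{s:|h(s)|\le a\}$ has measure at most $Ca$ for small $a$.

For $p\le2$,
$$\int w\varepsilon^2\,dx\le2\delta^2\int\langle x\rangle^{-2-\delta}dx+2N^{-2}\int w\,dx\le C(\delta+N^{-\delta})=2C\delta.$$
Let $\delta\to0$. Then $w\to1$ pointwise, and Fatou's lemma gives $\psi_j=\psi_j^0$ almost everywhere. Thus $E_\theta|C_j|=2z$ for all $\theta$, which proves (i).

For (ii), Fubini's theorem gives Pratt's identity $E_\theta|C_j|=\int\mathrm{pr}_\theta(t\in C_j)\,dt$. The point $\theta+(t-\theta_j)v_j$ has $j$th entry $t$, and its Mahalanobis distance from $\theta$ is $|t-\theta_j|$. Validity at that point and the Neyman–Pearson lemma give
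$$\mathrm{pr}_\theta(t\in C_j)\ge\Phi(z_1-|t-\theta_j|).$$
The integral of the right side is $2z\kappa_\alpha$.

For (iii), fix $j$ and $t$. Under the prior, the other entries of $T$ are independent of $(\theta_j,T_j)$. After averaging over them, the event $t\in C_j$ is a randomized acceptance rule based on $T_j$, with probability at least $1-\alpha$ under $N(t,1)$.

By the Neyman–Pearson lemma, its probability under $F_G$ is at least that of a sublevel set of the convex likelihood ratio in Lemma A2, with null probability $1-\alpha$. This set can be taken to be an interval or a half-line, so its probability is at least $\inf_ug_{F_G}(t,u)$. Integration over $t$ completes the proof. $\square$
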